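\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\para}[1]{\medskip\noindent\textbf{#1.}}
\newcommand{\bs}{\backslash}
\newcommand{\Hf}{\mathfrak{H}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator*{\avg}{avg}

\title{Arithmeticity of the monodromy of curves\\ on Hilbert modular surfaces}
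\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that an algebraic curve on a Hilbert modular surface is either a Kobayashi geodesic or has monodromy of finite index in the Hilbert modular group. The same holds on every irreducible quotient of the bidisk. This determines, for every family of abelian surfaces with real multiplication, whether its monodromy is arithmetic or thin. As an application we obtain a numerical criterion, by which the Wiman-Edge pencil has arithmetic monodromy because its number of singular members is odd.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Hf$ be the upper half-plane, let $G=\PSL_2(\R)$, and let $\Gamma\subset G\times G$ be an irreducible lattice. The quotient $Y:=\Gamma\bs\Hf^2$ is a quasi-projective surface. A \emph{period map} from a smooth connected quasi-projective variety $\Bc$ to $Y$ consists of a homomorphism $\rho:\pi_1(\Bc)\to\Gamma$ and a $\rho$-equivariant holomorphic map
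\[
f=(f_1,f_2):\widetilde\Bc\to\Hf^2
\]
on the universal cover. Its \emph{monodromy group} is $\Lambda:=\rho(\pi_1(\Bc))$. We write $\Lambda_1,\Lambda_2\subset G$ for the two projections of $\Lambda$. After a finite cover of the base, each of the following gives rise to a period map.

\begin{enumerate}
\item A family of abelian surfaces with real multiplication by a real quadratic field $K$. Here $\Gamma$ is commensurable with $\PSL_2(\Oc_K)$ and $Y$ is a \emph{Hilbert modular surface}.
\item A family of curves with a finite group action, whose homology has an isogeny module of rank two over such a field $K$. The Wiman-Edge pencil of genus $6$ curves with icosahedral symmetry is an example.
\item A family of K3 surfaces whose generic transcendental lattice has rank $4$ and nonsquare discriminant.
\item Any algebraic curve on a quaternionic Shimura surface. These surfaces include all the compact $Y$.
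\end{enumerate}

Griffiths and Schmid \cite{GS} asked whether monodromy groups are arithmetic. On $Y$ there is one known source of counterexamples. An irreducible algebraic curve in $Y$ is a \emph{Kobayashi geodesic} if it is the image of the graph of a holomorphic map from one factor of $\Hf^2$ to the other; see M\"oller-Viehweg \cite{MV}. Its monodromy group is discrete in that factor, and so has infinite index in $\Gamma$. Unless the curve is a Shimura curve, this group is also Zariski dense, hence \emph{thin}. Examples come from triangle groups \cite{CW} and from Teichm\"uller curves in genus two \cite{Mc}.

In the other direction, Farb and Looijenga \cite{FL} proved that the monodromy of the Wiman-Edge pencil has finite index in $\SL_2(\Z[\sqrt5])$, and Stover \cite{St} then described it by congruence conditions. The proof in \cite{FL} computes the local monodromies and finds two unipotent elements to which a criterion of Benoist-Oh \cite{BO} applies. That method needs explicit matrices, and it cannot be used if the family is complete or $Y$ is compact. Our main result is that the Kobayashi geodesics are the only obstruction.

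\begin{theorem}[{\bf Arithmeticity of the monodromy}]\label{theorem:main}
For every nonconstant period map to $Y$, exactly one of the following holds.
\begin{enumerate}
\item[(i)] The monodromy group $\Lambda$ has finite index in $\Gamma$.
\item[(ii)] For some $i\in\{1,2\}$ the group $\Lambda_i$ is a lattice in $G$, and $f$ takes its values in the graph of a holomorphic map from the $i$th factor of $\Hf^2$ to the other. In particular $\Bc$ maps to a Kobayashi geodesic.
\end{enumerate}
\end{theorem}

In both cases $\Lambda$ is finitely presented. If $\Gamma=\PSL_2(\Oc_K)$, then in case (i) it is a congruence subgroup, by Serre \cite{Se}. The irreducibility of $\Gamma$ cannot be dropped: Nori \cite{No2} found a curve in a product of two modular curves whose monodromy group is not finitely presented.

Theorem \ref{theorem:main} can be read as a Lefschetz theorem. The weak Lefschetz theorems of Nori \cite{No1} and Napier-Ramachandran \cite{NR} require a positive normal bundle. On $Y$ no positivity is needed.

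\begin{corollary}[{\bf A Lefschetz theorem for all curves}]\label{cor:lefschetz}
Assume that $\Gamma$ is torsion free. If $Z\subset Y$ is an irreducible algebraic curve that is not a Kobayashi geodesic, then the fundamental group of its normalization has finite index image in $\pi_1(Y)$.
\end{corollary}

The theorem also reduces arithmeticity to a computation of degrees. Let $\Bc$ be the complement of a finite set $S$ in a projective curve $\overline\Bc$ of genus $g$. Call a period map on $\Bc$ \emph{semistable} if $\rho$ is given with a lift to $\SL_2(\R)^2$ whose local monodromy at each point of $S$ is unipotent and nontrivial. The two Hodge line bundles then extend canonically to line bundles $L_1,L_2$ on $\overline\Bc$.

\begin{corollary}[{\bf A numerical criterion}]\label{cor:numerical}
Suppose that the period map is semistable and that $\Bc\to Y$ is generically injective. Then $\Lambda$ has finite index in $\Gamma$ if and only if
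\[
2\deg L_i<2g-2+|S|\qquad\text{for } i=1,2.
\]
This is always the case when $|S|$ is odd.
\end{corollary}

For the Wiman-Edge pencil $|S|=5$, and we recover the theorem of Farb and Looijenga without computing a matrix (\S\ref{subsection:WE}). We obtain no bound for the index, and we do not treat Hilbert modular varieties of dimension three or more; see Question \ref{question}.

It is an open problem, related to a question of Benoist, whether every discrete subgroup of $G\times G$ with dense projections is a lattice; see \cite[\S3.1]{BFMvL}. What we prove is that the answer is yes for monodromy groups.

\para{Method of proof of Theorem \ref{theorem:main}}
In \S\ref{section:maps} we reduce to the case that $\Bc$ is a curve and that both $\Lambda_i$ are dense in $G$. We must then show that $X:=\Lambda\bs\Hf^2$ has finite volume. Fix $o\in\Hf$. There are two steps.

The first step, in \S\ref{section:walk}, is to discretize Brownian motion on $\Bc$ into a random walk on $\Lambda$. Let $\gamma=(\gamma_1,\gamma_2)$ be a position of this walk. Because $f_1$ and $f_2$ are holomorphic, each of the points $\gamma_1o$ and $\gamma_2^{-1}o$ is spread evenly over the large circles about $o$. Because $\Lambda$ is Zariski dense, the two radii have nondegenerate joint Gaussian fluctuations.

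The second step, in \S\ref{section:arith}, is to show that these properties force $\Lambda$ to be a lattice. By the local spectral gap theorem of Boutonnet, Ioana and Salehi Golsefidy \cite{BISG}, a slowly varying function on $X$ is nearly constant on each large circle in $\Hf\times\{o\}$, and on each large circle in $\{o\}\times\Hf$. Now $(\gamma_1o,o)$ and $(o,\gamma_2^{-1}o)$ are the same point of $X$. So the walk matches each circle of one family with many circles of the other, and the function is nearly constant on a whole range of circles. We deduce that the measures carried by these ranges cannot escape to infinity in $X$, and that they have a subsequence converging to a multiple of the volume.

Two ideas in the second step have precedents. Machado and Yifrach \cite{MY} use the local spectral gap of a projection in their work on the Stuck-Zimmer conjecture, and Lemma \ref{lemma:annulus} is in the same spirit. The use of the variance of a log-density to control its gradient, in Proposition \ref{prop:smooth}, is modeled on work of Salez \cite{Sa} on the cutoff phenomenon.

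\section{Some facts about equivariant holomorphic maps}\label{section:maps}

In this section we dispose of the case in which a projection of $\Lambda$ is discrete. The arguments are standard.

\medskip
\emph{Convention.} We give $\Hf$ the metric $d$ of curvature $-1$, so that holomorphic maps $\Hf\to\Hf$ are $1$-Lipschitz. We write $D(x,R)$ for a closed disk in $\Hf$ and $B(z,R)$ for a closed ball in $\Hf^2$. The symbol $\lesssim$ denotes an inequality up to a constant factor. We use Stokes' theorem in the following form: on a complete Riemannian manifold, an integrable vector field whose divergence is integrable or nonnegative has total divergence zero.

\subsection{Rigidity}
Let $C=\pi\bs\Hf$ be a hyperbolic surface of finite area, with $\pi\subset G$ torsion free.

\begin{lemma}\label{lemma:rigid}
Let $F:\Hf\to\Hf$ be a nonconstant holomorphic map that is equivariant for a homomorphism $\sigma:\pi\to G$.
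\begin{enumerate}
\item[(i)] The group $\sigma(\pi)$ has no finite orbit in $\Hf\cup\partial\Hf$. It is therefore discrete or dense in $G$.
\item[(ii)] Every $\sigma$-equivariant holomorphic or antiholomorphic map $F':\Hf\to\Hf$ equals $F$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Stokes' theorem on $C$, a subharmonic function on $\Hf$ whose gradient is bounded and $\pi$-invariant is harmonic.

If (i) fails, then a finite index subgroup of $\sigma(\pi)$ fixes a point, which we may take to be $\infty$ or some $x\in\Hf$. The function $-\log\operatorname{Im}F$, resp.\ $\log\cosh d(x,F)$, has bounded invariant gradient. Its Laplacian is positive wherever $dF\ne0$, a contradiction.

For (ii), the function $\log\cosh d$ is smooth, convex and Lipschitz on $\Hf^2$. Off the diagonal, its Hessian is positive on every vector whose first component is transverse to the geodesic joining the two points. As $(F,F')$ is harmonic and $F$ is conformal, $\log\cosh d(F,F')$ is subharmonic, with positive Laplacian wherever $F\neq F'$ and $dF\ne0$. Hence $F=F'$.
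\end{proof}

\subsection{Monodromy with a discrete projection}
Since $\Gamma$ is irreducible, each of its projections to $G$ is injective and has dense image. The same holds for its finite index subgroups, so the two cases of Theorem \ref{theorem:main} exclude each other.

The theorem is insensitive to replacing $\Gamma$ by a finite index subgroup and $\Bc$ by the corresponding finite cover. \emph{Until the end of \S\ref{section:arith} we therefore assume that $\Gamma$ is torsion free.}

Suppose first that $\Bc$ is a curve. Since $f$ is nonconstant, $\Bc$ is a hyperbolic surface $C=\pi\bs\Hf$ of finite area. Both $f_1$ and $f_2$ are nonconstant. Indeed, if $f_2$ were constant then $\Lambda_2\cong\Lambda\cong\Lambda_1$ would be abelian, and $f_1$ would be constant by Lemma \ref{lemma:rigid}(i). So each $\Lambda_i$ is discrete or dense.

\begin{proposition}\label{prop:discrete}
If $\Lambda_1$ is discrete, then it is a lattice, and $f_2=\varphi\circ f_1$ for a holomorphic map $\varphi:\Hf\to\Hf$. The map $\varphi$ depends only on $\Lambda$.
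\end{proposition}
\begin{proof}
The map $f_1$ induces a nonconstant holomorphic map from $C$ to $C':=\Lambda_1\bs\Hf$. As $C$ carries no nonconstant negative subharmonic function, $C'$ has no Green function. Since $\Lambda_1$ is finitely generated, $C'$ then has finite area, and $C\to C'$ is algebraic by Picard's theorem.

Choose a nonempty Zariski open $U\subset C'$ and a finite \'etale Galois cover $U'\to U$ that factors through $C$. The map $f$ defines a holomorphic section of the pullback to $U'$ of the flat disk bundle $\Lambda\bs\Hf^2\to C'$. By Lemma \ref{lemma:rigid}(ii) it is the only such section. So it is Galois invariant and descends to $U$, and it extends to $C'$ by Riemann's extension theorem. This section is the graph of the desired $\varphi$. It is equivariant for $\Lambda_1\cong\Lambda\to\Lambda_2$, and so is determined by $\Lambda$, again by Lemma \ref{lemma:rigid}(ii).
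\end{proof}

Now let $\Bc$ have any dimension. A general curve section $C$ of an affine open subset of $\Bc$ has $\pi_1(C)\to\pi_1(\Bc)$ surjective \cite{GM}, and $f$ is nonconstant on it. All such curves have monodromy group $\Lambda$, and they sweep out a dense subset of $\Bc$. If $\Lambda_1$ is discrete, then $f_2=\varphi\circ f_1$ holds on each of them with the same $\varphi$, hence everywhere. The same applies to $\Lambda_2$. This reduces Theorem \ref{theorem:main} to the following statement.

\begin{theorem}\label{theorem:dense}
If $\Bc=C$ is a curve and $\Lambda_1,\Lambda_2$ are dense in $G$, then $\Lambda$ is a lattice in $G\times G$.
\end{theorem}

\begin{remark}\label{rem:zariski}
Each $\Lambda_i$ is Zariski dense in $G$. By Goursat's lemma, $\Lambda$ is then Zariski dense in $G\times G$ unless it lies in the graph of conjugation by an isometry of $\Hf$. In that case both $\Lambda_i$ are discrete, and Lemma \ref{lemma:rigid}(ii) shows that $\varphi$ is this isometry, so that the image of $\Bc$ is totally geodesic. In particular $\Lambda$ is Zariski dense in the situation of Theorem \ref{theorem:dense}.
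\end{remark}

\section{A random walk on the monodromy group}\label{section:walk}

We keep the hypotheses of Theorem \ref{theorem:dense}. The goal of this section is to construct a measure on $\Lambda$ that records everything we need to know about $f$.

Fix $o\in\Hf$. After conjugating $\Gamma$ we may assume that $f(o)=(o,o)$. For $\delta\in\pi$ we put $|\delta|:=d(o,\delta o)$ and write $\rho(\delta)=(\delta_1,\delta_2)$. For $\gamma\in G\times G$ we put
\[
\beta(\gamma):=\big(d(o,\gamma_1o),\,d(o,\gamma_2o)\big)\in\R^2 .
\]
Since $\delta_io=f_i(\delta o)$, both coordinates of $\beta(\rho(\delta))$ are at most $|\delta|$. We also fix $r>0$ so small that the disks $D(\delta o,2r)$, $\delta\in\pi$, are pairwise disjoint.

\subsection{Discretization of Brownian motion}
The next lemma is the discretization procedure of Furstenberg \cite{Fu} and Lyons-Sullivan \cite{LS}. See Deroin-Dujardin \cite[\S2]{DD} for a detailed treatment in the presence of cusps.

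\begin{lemma}\label{lemma:discretize}
There is a probability measure $m$ on $\pi$ with full support such that $\sum_\delta m(\delta)e^{a|\delta|}<\infty$ for some $a>0$, and
\[
\sum_{n\ge0}m^{*n}(\delta)\lesssim e^{-|\delta|}\qquad(\delta\in\pi).
\]
\end{lemma}
\begin{proof}
For $p\in D(\delta o,r)$, let $\varepsilon_p$ be the law of the point where Brownian motion started at $p$ leaves $D(\delta o,2r)$. By Harnack's inequality $\varepsilon_p\ge\theta\varepsilon_{\delta o}$ for some fixed $\theta\in(0,1)$.

Start a Brownian path at $o$ and run it until it leaves $D(o,2r)$. Then repeat the following round. Run the path until it enters some $D(\delta o,r)$, say at $p$; continue until it leaves $D(\delta o,2r)$, say at $q$; and stop there with probability $\theta\,(d\varepsilon_{\delta o}/d\varepsilon_p)(q)$. Each round ends in a stop with probability $\theta$. Let $m$ be the law of the element $\delta$ at which we stop. It has full support, and given $\delta$ the stopping point has law $\varepsilon_{\delta o}$.

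The Laplacian of $C$ has a spectral gap, so the bottom of the Dirichlet spectrum of the complement of a disk in $C$ is positive. The time needed to hit that disk therefore has exponential tails, uniformly for starting points in a compact set. Hence so does the distance traveled in $\Hf$ during one round. As the number of rounds is geometric, $m$ has an exponential moment.

For a positive harmonic function $h$ on $\Hf$, optional stopping gives $\sum_\delta m(\delta)h(\delta o)\le h(o)$. Applying this to the translates of $h$, we see that $\delta\mapsto h(\delta o)$ is superharmonic for the $m$-walk. So the walk visits $\delta$ with probability at most $h(o)/h(\delta o)$. For a suitable Poisson kernel $h$ this ratio is $e^{-|\delta|}$. In particular the walk is transient, and the expected number of visits to $\delta$ is $\lesssim e^{-|\delta|}$.
\end{proof}

\subsection{The Green measure}
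The following consequence of Lindel\"of's principle is the key use of holomorphy.

\begin{lemma}\label{lemma:lindelof}
For $i=1,2$ and all $x\in\Hf$ we have
\[
\sum_{\delta\in\pi:\ d(\delta_io,x)\le1}e^{-|\delta|}\lesssim e^{-d(o,x)}.
\]
\end{lemma}
\begin{proof}
We use the unit disk model with $o=0$. For $x\neq0$, Jensen's formula for the bounded function $(f_i-x)/(1-\bar xf_i)$ gives
\[
\sum_{f_i(q)=x}-\log|q|\ \le\ -\log|x|.
\]
Here $-\log|q|=\log\coth(d(o,q)/2)\ge 2e^{-d(o,q)}$.

Since $f_i$ is open, $f_i(D(o,r))\supset D(o,2\epsilon)$ for some $\epsilon>0$. If $d(\delta_io,x)\le2\epsilon$, then by equivariance $D(\delta o,r)$ contains a point $q$ with $f_i(q)=x$. Different $\delta$ give different points $q$. So if $d(o,x)\ge\epsilon$, then
\[
\sum_{\delta:\ d(\delta_io,x)\le2\epsilon}e^{-|\delta|}\lesssim-\log|x|\lesssim e^{-d(o,x)}.
\]
The lemma follows by covering a disk of radius $1$ by boundedly many disks of radius $2\epsilon$ whose centers have distance at least $\epsilon$ from $o$.
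\end{proof}

We also need the local limit theorem for the Cartan projection. For $G\times G$ it reads as follows; see \cite[Chapter 17]{BQ}.

\begin{theorem}[{\bf Benoist-Quint}]\label{theorem:LLT}
Let $\mu$ be a probability measure on $G\times G$ with a finite exponential moment, whose support generates a Zariski dense semigroup. There exist $\lambda=(\lambda_1,\lambda_2)\in\R_{>0}^2$ and a nondegenerate centered Gaussian density $p$ on $\R^2$ with the following property. For every bounded open convex $U\subset\R^2$ and every $M>0$,
\[
n\,\mu^{*n}\{\gamma:\beta(\gamma)\in n\lambda+v+U\}-\operatorname{area}(U)\,p(v/\sqrt n)\longrightarrow0\qquad(n\to\infty),
\]
uniformly for $|v|\le M\sqrt n$.
\end{theorem}

Given $\lambda_1,\lambda_2>0$ and a large real number $t$, we define the \emph{windows}
\[
I_i(t):=[\lambda_it,\ \lambda_it+\sqrt t\,]\qquad(i=1,2).
\]
Let $J_i=J_i(t)$ be the set of integers within distance $1$ of $I_i(t)$. For integers $k,l$ put
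\[
\Lambda_{k,l}:=\{\gamma\in\Lambda:\ \beta(\gamma)\in(k,l)+(-\tfrac12,\tfrac12)^2\}.
\]
These sets are pairwise disjoint.

\begin{proposition}[{\bf The Green measure}]\label{prop:green}
There exist $\lambda_1,\lambda_2>0$ and a positive measure $\Gc$ on $\Lambda$ such that:
\begin{enumerate}
\item[(G1)] For all $x\in\Hf$, both $\Gc\{\gamma:\gamma_1o\in D(x,1)\}$ and $\Gc\{\gamma:\gamma_2^{-1}o\in D(x,1)\}$ are $\lesssim e^{-d(o,x)}$.
\item[(G2)] For all large $t$ and all $(k,l)\in J_1(t)\times J_2(t)$ we have $\Gc(\Lambda_{k,l})\gtrsim t^{-1/2}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Put $\mu:=\rho_*m$ and $\Gc:=\sum_{n\ge0}\mu^{*n}$. Property (G1) follows from Lemmas \ref{lemma:discretize} and \ref{lemma:lindelof}; for the second bound, note that $|\delta^{-1}|=|\delta|$.

The measure $\mu$ has an exponential moment, and its support $\Lambda$ is Zariski dense by Remark \ref{rem:zariski}. Take $\lambda$ as in Theorem \ref{theorem:LLT}. For each integer $n\in[t,t+\sqrt t]$ we have $|(k,l)-n\lambda|\lesssim\sqrt n$, and so $\mu^{*n}(\Lambda_{k,l})\gtrsim1/t$. Summing over these $n$ gives (G2).
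\end{proof}

\section{Arithmeticity of the monodromy}\label{section:arith}

The lattice $\Gamma$ is arithmetic \cite{Ma}, so that each $\operatorname{Ad}(\Lambda_i)$ has algebraic entries in a suitable basis of the Lie algebra of $G$. In view of Proposition \ref{prop:green}, Theorem \ref{theorem:dense} is therefore a special case of the following criterion. Its proof occupies this section.

\begin{theorem}[{\bf A criterion for finite covolume}]\label{theorem:criterion}
Let $\Lambda\subset G\times G$ be a torsion free discrete subgroup. Assume that each $\Lambda_i$ is dense in $G$ and that $\operatorname{Ad}(\Lambda_i)$ has algebraic entries in some basis. If $\Lambda$ carries a measure $\Gc$ satisfying (G1) and (G2), then $\Lambda$ is a lattice.
\end{theorem}

We identify functions on $X:=\Lambda\bs\Hf^2$ with $\Lambda$-invariant functions on $\Hf^2$. We write $\nabla_i$ and $\Delta_i$ for the gradient and the Laplacian in the $i$th variable. For such a function $\Phi$ we put
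\[
\osc_R\Phi(z):=\sup_{z'\in B(z,R)}|\Phi(z')-\Phi(z)|.
\]
We define $\osc^i_R\Phi(z)$ in the same way, except that $z'$ may differ from $z$ only in the $i$th coordinate. These are again functions on $X$. Finally,
\[
A(s,R):=\{x\in\Hf:\ |d(o,x)-s|\le R\}
\]
is an annulus, and $\avg$ denotes an average with respect to area.

\subsection{Functions on a large annulus}
Density and algebraicity enter through the following case of \cite[Theorem A]{BISG}.

\begin{theorem}[{\bf Boutonnet-Ioana-Salehi Golsefidy}]\label{theorem:BISG}
Let $H\subset G$ be a dense subgroup such that $\operatorname{Ad}(H)$ has algebraic entries in some basis, and let $\Omega\subset G$ be compact with nonempty interior. There is a finite set $T\subset H$ such that
\[
\int_\Omega|F(h)|^2\,dh\lesssim\sum_{\tau\in T}\int_\Omega|F(\tau^{-1}h)-F(h)|^2\,dh
\]
for all $F\in L^2(G)$ with $\int_\Omega F=0$.
\end{theorem}

The constant is independent of $F$, so we may apply the theorem to right translates of a given function. This gives an inequality on annuli that is uniform in the radius.

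\begin{lemma}\label{lemma:annulus}
For every $R\ge1$ there is an $N\ge1$ with the following property. For every continuous function $\Phi$ on $X$ and every $s\ge R+2$, there is a number $a$ such that
\[
\avg_{x\in A(s,R)}|\Phi(x,o)-a|^2\lesssim\avg_{x\in A(s,R+1)}\big(\osc_N^2\Phi(x,o)\big)^2.
\]
The implied constant is independent of $\Phi$ and $s$. The same holds with the two factors exchanged.
\end{lemma}
\begin{proof}
Apply Theorem \ref{theorem:BISG} to $H=\Lambda_1$ and $\Omega=\{h:ho\in D(o,R+1)\}$. Lift the elements of $T$ to elements $\gamma\in\Lambda$, and let $N\geq 1$ bound $d(o,\gamma_2o)$ for all of them.

Choose $x_s\in\Hf$ with $d(o,x_s)=s$. Put $F(h):=\Phi(hx_s,o)-a$, where $a$ is chosen so that $\int_\Omega F=0$; we cut $F$ off outside a large compact set. By $\Lambda$-invariance,
\[
|F(\gamma_1^{-1}h)-F(h)|=|\Phi(hx_s,\gamma_2o)-\Phi(hx_s,o)|\le\osc^2_N\Phi(hx_s,o).
\]
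So the lemma holds if both averages are taken with respect to the image of Haar measure on $\Omega$ under $h\mapsto hx_s$.

Up to a constant independent of $s$, the density of this image at $x$ is the proportion of the circle of radius $s$ about $x$ that lies in $D(o,R+1)$. This proportion vanishes outside $A(s,R+1)$. It is $\lesssim e^{-s}$, because by convexity the part of the circle in $D(o,R+1)$ is no longer than the boundary of that disk. It is $\gtrsim e^{-s}$ on $A(s,R)$, because there this part contains an arc of length $1$. Both annuli have area comparable to $e^s$, and the lemma follows.
\end{proof}

\subsection{Functions on a window}
Let $\nu^i_t$ be the law of a random point of $\Hf$ whose direction from $o$ is uniform and whose distance from $o$ is uniform in $I_i(t)$. We also regard $\nu^1_t$ and $\nu^2_t$ as probability measures on $X$, by means of the maps $x\mapsto(x,o)$ and $y\mapsto(o,y)$ respectively.

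On its support, the density of $\nu_t^i$ is comparable to $t^{-1/2}e^{-d(o,\cdot)}$. So for fixed $R\ge1$ and any measurable $\psi\ge0$ on $\Hf$,
\begin{equation}\label{eq:compare}
\int\psi\,d\nu^i_t\ \lesssim\ t^{-1/2}\sum_{k\in J_i}\avg_{A(k,R)}\psi\ \lesssim\ \int\psi\,d\nu^i_t+t^{-1/2}\sup\psi .
\end{equation}

Lemma \ref{lemma:annulus} produces one constant for each annulus. We now use $\Gc$ to show that a single constant serves for both windows.

\begin{proposition}[{\bf The window inequality}]\label{prop:window}
There is an $N\geq 1$ with the following property. For all large $t$ and every $L$-Lipschitz function $\Phi$ on $X$, there is a number $a$ such that
\[
\int|\Phi-a|^2\,d\nu^1_t+\int|\Phi-a|^2\,d\nu^2_t\lesssim\Ec,
\]
where
\[
\Ec:=\int(\osc^2_N\Phi)^2\,d\nu^1_t+\int(\osc^1_N\Phi)^2\,d\nu^2_t+L^2t^{-1/2}.
\]
The implied constant is independent of $t$ and $\Phi$.
\end{proposition}
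\begin{proof}
Apply Lemma \ref{lemma:annulus} with $R=2$ to both factors. This gives $N$ and numbers $a_k$ ($k\in J_1$) and $b_l$ ($l\in J_2$). Put
\[
\phi_k(x):=|\Phi(x,o)-a_k|+\osc^2_1\Phi(x,o),\qquad
\psi_l(y):=|\Phi(o,y)-b_l|+\osc^1_1\Phi(o,y).
\]
By that lemma and \eqref{eq:compare},
\begin{equation}\label{eq:annuli}
\sum_{k\in J_1}\avg_{A(k,2)}\phi_k^2+\sum_{l\in J_2}\avg_{A(l,2)}\psi_l^2\lesssim\sqrt t\,\Ec .
\end{equation}

Let $\gamma\in\Lambda_{k,l}$ and $x,y\in D(o,1)$. We have
\[
|\Phi(\gamma_1x,y)-a_k|\le\phi_k(\gamma_1x),\qquad|\Phi(x,\gamma_2^{-1}y)-b_l|\le\psi_l(\gamma_2^{-1}y).
\]
Since $\Phi(\gamma_1x,y)=\Phi(x,\gamma_2^{-1}y)$, it follows that $|a_k-b_l|\le\phi_k(\gamma_1x)+\psi_l(\gamma_2^{-1}y)$. Squaring and integrating over $x$ and $y$ gives
\[
|a_k-b_l|^2\lesssim\int_{D(\gamma_1o,1)}\phi_k^2+\int_{D(\gamma_2^{-1}o,1)}\psi_l^2 .
\]
These two disks lie in $A(k,2)$ and $A(l,2)$ respectively. Multiply by $\Gc(\gamma)$ and sum over $\gamma\in\Lambda_{k,l}$ and $(k,l)\in J_1\times J_2$. For fixed $k$, property (G1) bounds the sum of the first terms by
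\[
\int_{A(k,2)}\phi_k(x)^2\,\Gc\{\gamma:\gamma_1o\in D(x,1)\}\,dx\lesssim\avg_{A(k,2)}\phi_k^2 .
\]
The second terms are bounded in the same way for fixed $l$. By \eqref{eq:annuli} we obtain
\[
\sum_{k,l}\Gc(\Lambda_{k,l})\,|a_k-b_l|^2\lesssim\sqrt t\,\Ec .
\]
By (G2), the mean of $|a_k-b_l|^2$ over $J_1\times J_2$ is then $\lesssim\Ec$.

Let $a$ be the mean of the $a_k$. By convexity the mean of $|b_l-a|^2$ is $\lesssim\Ec$, and hence so is the mean of $|a_k-a|^2$. Together with \eqref{eq:annuli} and \eqref{eq:compare}, this proves the proposition.
\end{proof}

\subsection{Smoothing the windows}
We want to apply Proposition \ref{prop:window} to functions made from the measures $\nu^i_t$ themselves, and for this we must smooth them. For $z=(x,y)$ and $w=(x',y')$ in $\Hf^2$ put
\[
\kappa(z,w):=\big(2\pi\cosh^2d(x,x')\big)^{-1}\big(2\pi\cosh^2d(y,y')\big)^{-1}.
\]
This is a smooth, symmetric, $G\times G$-invariant kernel of total mass $1$, and its first and second derivatives are $\lesssim\kappa$. Define
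\[
u^i_t(z):=\int_X\sum_{\gamma\in\Lambda}\kappa(z,\gamma w)\,d\nu^i_t(w).
\]
Then $u^i_t$ is a probability density on $X$. It is the law of the point obtained by choosing $w$ according to $\nu^i_t$ and then making a jump with density $\kappa(\cdot,w)$. The length of the jump has a fixed distribution with exponential tails.

The bounds on $\kappa$ show that $u^i_t$ is everywhere finite and positive, of class $C^2$, and satisfies
\begin{equation}\label{eq:harnack}
|\nabla u^i_t|+|\nabla^2u^i_t|\lesssim u^i_t
\end{equation}
uniformly in $t$. We call a family of $C^2$ functions on $X$ \emph{tame} if their gradients and Hessians are uniformly bounded. Thus the functions $\log u^i_t$ form a tame family.

The next lemma lets us pass between $u^i_t$ and $\nu^i_t$. For $\Psi\ge0$ we put $\Psi^{(R)}(z):=\sup_{B(z,R)}\Psi$.

\begin{lemma}\label{lemma:transfer}
Let $t_n\to\infty$, and let $\Psi_n\ge0$ be uniformly Lipschitz functions on $X$. Then $\Psi_n\to0$ in $u^i_{t_n}$-probability if and only if, for every $R$, $\Psi_n^{(R)}\to0$ in $\nu^i_{t_n}$-probability.
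\end{lemma}
\begin{proof}
If $\Psi_n^{(R)}(w)>\epsilon$, then $\Psi_n>\epsilon/2$ on a ball of fixed radius centered in $B(w,R)$. The jump from $w$ lands in this ball with a probability that is bounded below in terms of $R$ and $\epsilon$. This proves one implication. For the other, if $\Psi_n>\epsilon$ after the jump, then either $\Psi_n^{(R)}(w)>\epsilon$ or the jump has length greater than $R$.
\end{proof}

\begin{proposition}\label{prop:smooth}
The following hold for large $t$, with constants independent of $t$.
\begin{enumerate}
\item[(i)] For every $L$-Lipschitz $\Phi$ on $X$ there is a number $a$ with $\int_X|\Phi-a|^2(u^1_t+u^2_t)\lesssim L^2$.
\item[(ii)] If $t_n\to\infty$ and $E_n\subset X$, then $\int_{E_n}u^1_{t_n}\to0$ if and only if $\int_{E_n}u^2_{t_n}\to0$.
\item[(iii)] We have $\int_X|\nabla_1u^1_t|\to0$ as $t\to\infty$.
\end{enumerate}
\end{proposition}
\begin{proof}
Part (i) follows from Proposition \ref{prop:window}, since $\Ec\lesssim L^2$ and the length of the jump has a finite second moment.

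For (ii), apply (i) to $\Phi=\log(u^1_t/u^2_t)$. Both $\int\Phi u^1_t$ and $\int\Phi u^2_t$ are within bounded distance of $a$. By Jensen's inequality the first is $\ge0$ and the second is $\le0$. So $a$ is bounded, and $\int\Phi^2(u^1_t+u^2_t)\lesssim1$. For every $E\subset X$ and $M>0$ we conclude that
\[
\int_Eu^2_t\le e^M\int_Eu^1_t+O(M^{-2}),
\]
and likewise with $u_t^1$ and $u_t^2$ exchanged. This gives (ii).

For (iii), write $u=u^1_t$ and apply (i) to $\log u$. Let $E$ be the set where $|\log u-a|<M$. Then the complement of $E$ has $u$-mass $\lesssim M^{-2}$. Let $\psi$ be the truncation of $\log u-a$ to $[-M,M]$, and put $\chi(w):=\int_{\Hf^2}\kappa(z,w)\psi(z)\,dz$. Then $|\chi|\le M$ and $|\nabla\chi|\lesssim M$.

By \eqref{eq:harnack} we may integrate by parts on $X$. Since $\Delta_1$ has the same effect on $\kappa(z,w)$ in $z$ as in $w$, we get
\[
\int_E\frac{|\nabla_1u|^2}{u}=\int_X\langle\nabla_1u,\nabla_1\psi\rangle=-\int_X\psi\,\Delta_1u=-\int\Delta_1\chi\,d\nu^1_t .
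\]
Let $\bar\chi(s)$ be the mean of $\chi(\cdot,o)$ over the circle of radius $s$ about $o$. The mean of $\Delta_1\chi$ over this circle is $\bar\chi''+\coth(s)\bar\chi'$. Hence
\[
\int\Delta_1\chi\,d\nu^1_t=t^{-1/2}\int_{I_1(t)}\Big((\bar\chi'+\bar\chi)'+(\coth s-1)\bar\chi'\Big)\,ds=O(Mt^{-1/2}).
\]
Using the Cauchy-Schwarz inequality on $E$ and \eqref{eq:harnack} on its complement, we find that
\[
\int_X|\nabla_1u|\lesssim(Mt^{-1/2})^{1/2}+M^{-2}.
\]
Now let $t\to\infty$ and then $M\to\infty$.
\end{proof}

\subsection{Almost invariant functions}
By Proposition \ref{prop:smooth}(iii), the density $u^1_t$ is almost invariant in the direction of the first factor. We show next that it is also almost ergodic for that direction.

\begin{proposition}[{\bf Asymptotic ergodicity}]\label{prop:ergodic}
Let $t_n\to\infty$, and let $(\Phi_n)$ be a tame sequence with $\int_X|\nabla_1\Phi_n|\,u^1_{t_n}\to0$. Then there are numbers $a_n$ such that $\Phi_n-a_n\to0$ in $u^1_{t_n}$-probability.
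\end{proposition}
\begin{proof}
We omit the subscript $t_n$. The main point is to show that $\Phi_n$ also varies slowly in the second variable.

The functions $|\nabla_1\Phi_n|$ are uniformly Lipschitz and tend to $0$ in $u^1$-probability. By Proposition \ref{prop:smooth}(ii) they do so in $u^2$-probability. Lemma \ref{lemma:transfer} then gives
\begin{equation}\label{eq:first}
|\nabla_1\Phi_n|^{(R)}\to0\quad\text{in $\nu^2$-probability, for every $R$.}
\end{equation}
So for every $N$ the uniformly bounded functions $\osc^1_N\Phi_n$ tend to $0$ in $L^2(\nu^2)$.

Fix $R$, and apply Lemma \ref{lemma:annulus} to the second factor with width $R+2$. By \eqref{eq:compare} we obtain numbers $b_l$, depending on $n$, such that
\[
t_n^{-1/2}\sum_{l\in J_2}\ \avg_{y\in A(l,R+2)}|\Phi_n(o,y)-b_l|^2\to0 .
\]
Suppose that $y\in A(l,1)$ and $\osc^2_R\Phi_n(o,y)>\epsilon$. Then $|\Phi_n(o,\cdot)-b_l|>\epsilon/2$ somewhere on $D(y,R)$. By the Lipschitz bound, the integral of $|\Phi_n(o,\cdot)-b_l|^2$ over $D(y,R+1)\subset A(l,R+2)$ is then at least a positive constant depending on $\epsilon$. Integrating over $y$, we see that the proportion of such $y$ in $A(l,1)$ is at most a constant, depending on $\epsilon$ and $R$, times the $l$th average above. So $\osc^2_R\Phi_n\to0$ in $\nu^2$-probability, by \eqref{eq:compare}. Since
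\[
\osc_R\Phi_n\le\osc^2_R\Phi_n+R\,|\nabla_1\Phi_n|^{(R)},
\]
this and \eqref{eq:first} show that $\osc_R\Phi_n\to0$ in $\nu^2$-probability, for every $R$.

We now return to the first window. The functions $\Psi_n:=\osc_1\Phi_n$ are uniformly Lipschitz, and
\[
\Psi_n^{(R)}\le2\osc_{R+1}\Phi_n,\qquad\osc_R\Phi_n\le(R+1)\Psi_n^{(R)}.
\]
By Lemma \ref{lemma:transfer}, $\Psi_n\to0$ in $u^2$-probability, and hence in $u^1$-probability. By the same lemma, $\osc_R\Phi_n\to0$ in $\nu^1$-probability for every $R$.

Thus the quantity $\Ec$ of Proposition \ref{prop:window} tends to $0$ along our sequence. So there are numbers $a_n$ with $\Phi_n-a_n\to0$ in $\nu^1$-probability. Since $|\Phi_n-a_n|^{(R)}\le|\Phi_n-a_n|+\osc_R\Phi_n$, a last application of Lemma \ref{lemma:transfer} completes the proof.
\end{proof}

\subsection{Finite volume}
Two ergodic invariant probability measures are equal or mutually singular. The next lemma is an asymptotic form of this fact. From now on we write $u_t$ for $u^1_t$. We measure the overlap of two of these densities by
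\[
\omega(s,t):=\int_X\frac{u_su_t}{u_s+u_t}.
\]
We have $\omega(t,t)=\frac12$. The function $\omega$ is continuous, because $t\mapsto\nu^1_t$ is continuous in total variation.

\begin{lemma}\label{lemma:dichotomy}
If $s_n,t_n\to\infty$, then every limit point of $\omega(s_n,t_n)$ is $0$ or $\frac12$.
\end{lemma}
\begin{proof}
Write $u=u_{s_n}$ and $v=u_{t_n}$, and put $\Phi_n:=u/(u+v)$. This is a tame sequence by \eqref{eq:harnack}, and
\[
(u+v)\,|\nabla_1\Phi_n|\le|\nabla_1u|+|\nabla_1v|.
\]
By Proposition \ref{prop:smooth}(iii), we may apply Proposition \ref{prop:ergodic} to $(\Phi_n)$ both along $(s_n)$ and along $(t_n)$. After passing to a subsequence, there are then $a,b\in[0,1]$ such that $\Phi_n\to a$ in $u$-probability and $\Phi_n\to b$ in $v$-probability. Now
\[
\omega(s_n,t_n)=\int\Phi_nv=\int(1-\Phi_n)u\qquad\text{and}\qquad\int\Phi_n^2\,v=\int\Phi_n(1-\Phi_n)\,u.
\]
In the limit, $\omega(s_n,t_n)\to b=1-a$ and $b^2=a(1-a)=b(1-b)$. So $b\in\{0,\frac12\}$.
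\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:criterion}]
By Lemma \ref{lemma:dichotomy} there is a $t_0$ such that $\omega(s,t)\ne\frac14$ for all $s,t\ge t_0$. Since $\omega$ is continuous and $\omega(t_0,t_0)=\frac12$, we have
\begin{equation}\label{eq:overlap}
\omega(t_0,t)>\tfrac14\qquad\text{for all }t\ge t_0 .
\end{equation}

The $u_t$ have total mass $1$ and satisfy \eqref{eq:harnack}, so they are locally bounded in $C^2$. Along some sequence $t\to\infty$ they therefore converge locally in $C^1$ to a function $u\ge0$ with $\int_Xu\le1$. The integrand of $\omega(t_0,t)$ is at most $u_{t_0}$. So dominated convergence and \eqref{eq:overlap} show that $u$ is not identically zero.

By Proposition \ref{prop:smooth}(iii) we have $\nabla_1u=0$. Thus $u$ is a continuous function of the second variable alone. It is invariant under the dense group $\Lambda_2$, and so it is constant. As a positive constant is integrable on $X$, the volume of $X$ is finite.
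\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:main}]
If one of the $\Lambda_i$ is discrete, then (ii) holds by \S\ref{section:maps}. Otherwise both are dense. Restricting to a general curve section and applying Proposition \ref{prop:green} and Theorem \ref{theorem:criterion}, we find that $\Lambda$ is a lattice in $G\times G$. As it is contained in the lattice $\Gamma$, it has finite index there.
\end{proof}

\section{Recognizing arithmetic monodromy}\label{section:period}

In this section we prove the corollaries stated in the introduction and return to the Wiman-Edge pencil. We no longer assume that $\Gamma$ is torsion free, except where stated.

\subsection{Criteria for arithmeticity}

\begin{proof}[Proof of Corollary \ref{cor:lefschetz}]
The normalization of $Z$ carries a nonconstant period map, whose monodromy group is the image of its fundamental group in $\pi_1(Y)=\Gamma$. In case (ii) of Theorem \ref{theorem:main}, $Z$ would be a Kobayashi geodesic.
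\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:numerical}]
The derivative of $f_i$ is the Kodaira-Spencer map
\[
\theta_i:L_i^{2}\to\Omega^1_{\overline\Bc}(\log S),
\]
which is nonzero. Near a point of $S$ with local coordinate $q=e^{2\pi\sqrt{-1}\tau}$, we can write $f_i$ as $c\tau$ plus a holomorphic function of $q$, with $c>0$. So $\theta_i$ has no zero in $S$. It follows that $2\deg L_i\le2g-2+|S|$, with equality if and only if $f_i$ has no critical point.

Suppose that equality holds for some $i$. Then the pullback of the hyperbolic metric by $f_i$ is a complete metric on $\Bc$, so that $f_i:\widetilde\Bc\to\Hf$ is an isomorphism. Hence $\Lambda_i$ is discrete and $\Lambda$ has infinite index.

Conversely, suppose that $\Lambda$ has infinite index. By Theorem \ref{theorem:main}, the map $\Bc\to Y$ factors through the map $\Bc\to\Lambda_i\bs\Hf$ induced by $f_i$, for some $i$. The latter is a generically injective holomorphic map of Riemann surfaces, and so is injective. Hence $f_i$ has no critical point, and equality holds.

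Equality is impossible if $2g-2+|S|$ is odd.
\end{proof}

If matrices for the monodromy are available, then two of them suffice to certify arithmeticity. In contrast with \cite{BO}, no unipotent element is needed.

\begin{corollary}
The monodromy group of a period map has finite index in $\Gamma$ if and only if each of $\Lambda_1$ and $\Lambda_2$ contains an elliptic element of infinite order.
\end{corollary}
\begin{proof}
If such elements exist, then neither $\Lambda_i$ is discrete. The period map is not constant, since otherwise $\Lambda$ would be finite. So we are in case (i) of Theorem \ref{theorem:main}. Conversely, if $\Lambda$ has finite index, then it has a torsion free subgroup whose projections are injective and dense. These projections meet the open set of elliptic elements of $G$.
\end{proof}

\subsection{The Wiman-Edge pencil}\label{subsection:WE}
The smooth members of the Wiman-Edge pencil are parametrized by the complement $\Bc$ of five points in $\mathbb P^1$. Farb and Looijenga attach to the pencil a period map with monodromy in $\SL_2(\Z[\sqrt5])$. The five singular members are nodal curves with rational components, so the local monodromies are unipotent and nontrivial \cite[\S4.1]{FL}. The period map is generically injective by the Torelli theorem \cite[\S5.1]{FL}. Since $5$ is odd, Corollary \ref{cor:numerical} shows that the monodromy group has finite index in $\SL_2(\Z[\sqrt5])$.

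\subsection{More than two factors}
The proof of Proposition \ref{prop:window} rests on the identification of $(\gamma_1o,o)$ with $(o,\gamma_2^{-1}o)$. With three factors, the point $(\gamma_1o,o,o)$ is identified with $(o,\gamma_2^{-1}o,\gamma_3^{-1}o)$. Lemma \ref{lemma:lindelof} controls each of the last two coordinates but not their joint distribution, and our argument does not apply.

\begin{question}\label{question}
Let $K$ be a totally real field of degree at least $3$. Is there a curve on a Hilbert modular variety of $K$ whose monodromy group is thin, but is discrete at no real place of $K$?
\end{question}

\end{document}
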